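\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\def\A{\mathbb A}
\def\F{\mathbb F}
\def\Gm{\mathbb G_{\rm m}}
\def\Ql{\overline{\mathbb Q}_\ell}
\def\E{\mathcal E}
\def\HH{\mathcal H}
\def\W{\mathcal W}
\def\Conf{\mathrm{Conf}}
\def\Sym{\mathrm{Sym}}

\begin{document}
\title{Degenerations of Toda and Seiberg--Witten curves, vanishing of cohomology, and moments of $L$-functions in thin families}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the family of hyperelliptic curves $y^2=P(x)^2-R(x)$, where $R\ne0$ is fixed and $P$ runs over the monic polynomials of degree $N$. For constant $R$ these are the spectral curves of the $N$-periodic Toda chain; in general they are Seiberg--Witten curves with fundamental matter. We prove that the cohomology of the base with coefficients in a large symplectic local system, indexed by a partition with boundedly many columns, vanishes in a range of degrees proportional to $N$. This holds in every characteristic other than two. We deduce the Conrey--Farmer--Keating--Rubinstein--Snaith asymptotics, with a power saving, for the $k$-th moment of the quadratic $L$-functions of discriminants $P^2-R$, for every $k$ and every fixed finite field of odd order that is large enough in terms of $k$.
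\end{abstract}

\tableofcontents

\section{Introduction}

A Toda curve of order $N$ is a hyperelliptic curve on which $N$ times the difference of the two points at infinity is a principal divisor. Those of the largest genus, $g=N-1$, have equations
\begin{equation}\label{curve}
y^2=P(x)^2-R(x),\qquad \deg P=N,
\end{equation}
with $R$ a nonzero constant. For a polynomial $R$ of degree less than $2N$, equation \eqref{curve} gives the Seiberg--Witten curves with fundamental hypermultiplets. Dragovi\'c and Shramchenko \cite{DS} describe Toda families locally, by differential equations, and Bogatyr\"ev and Gendron \cite{BG} determine their connected components. Our question is a global one: how does the cohomology of the curve \eqref{curve} vary over the whole family when $N$ is large? The family has only half the dimension of the family of all polynomials of degree $2N$, and it is far from being a generic slice of it.

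Let $X$ be the space of monic $P$ for which $P^2-R$ is squarefree, and let $V_\lambda$ be the symplectic local system on $X$ attached to a partition $\lambda$ with at most $k$ columns. We prove in Theorem \ref{thm_vanishing} that
\begin{equation}\label{intro_vanishing}
H^i(X,V_\lambda)=0\qquad\text{for}\quad i<\Big\lfloor\frac{|\lambda|^2}{10^4k^3N}\Big\rfloor .
\end{equation}
The bound depends neither on $R$ nor on the characteristic, which may be much smaller than $N$.

Over a finite field, \eqref{intro_vanishing} controls the distribution of the zeta functions of the curves. For a fixed odd $q>q_0(k)$ and a fixed nonzero $R\in\F_q[x]$ we obtain, in Theorem \ref{thm_moments} and Corollary \ref{cor_central},
\begin{equation}\label{intro_moments}
\frac1{\#X(\F_q)}\sum_{P\in X(\F_q)}L\big(\tfrac12,\chi_{P^2-R}\big)^k=\mathcal Q_k(N)+O(q^{-\delta N}),\qquad N\to\infty .
\end{equation}
Here $\delta>0$, and $\mathcal Q_k$ is the polynomial of degree $k(k+1)/2$ given by the recipe of \cite{CFKRS}, see also \cite{AK}. Constant $R$ give the analogues of the classical discriminants $n^2\pm4$. The corresponding real quadratic fields have the smallest possible regulator, $g+1$.

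For the family of \emph{all} squarefree discriminants, analytic methods give the moments of order $k\le3$ with a power saving, see \cite{Fl}. All its moments, for $q>q_0(k)$, were obtained by Bergstr\"om, Diaconu, Petersen and Westerland \cite{BDPW} and Miller, Patzt, Petersen and Randal-Williams \cite{MPPR}. Their proof rests on homological stability for braid groups, Borel's vanishing theorem, and the good reduction of configuration spaces. The family in \eqref{intro_moments} contains only about the square root of the number of all discriminants of its size, so that its second moment is already comparable in difficulty to the fourth moment of the full family. Over the integers, the first moment along $n^2-4$ is tied to the prime geodesic theorem \cite{BFR}. We know of no earlier asymptotic formula for a moment of order $k\ge2$ along these discriminants, over $\mathbb Z$ or over a fixed $\F_q$. As in \cite{BDPW,MPPR}, no single $q$ is shown to work for all $k$.

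Our proof does not use homological stability. It uses a special feature of the family \eqref{curve}: as $R$ is scaled to zero, the right hand side becomes a square and the curve degenerates maximally. By homogeneity, the cohomology of $X$ is computed by the nearby cycles of this degeneration. Two simple roots of $P$ circling each other act there by the square of a difference of vanishing cycles. A Laplacian estimate for these operators forces the Frobenius eigenvalues in the top degrees to be divisible by a higher power of $q$ than Deligne's bound allows. So this cohomology is zero.

The Laplacian estimate is modelled on those of Kostant \cite{Ko} and Garland \cite{Ga}. Vanishing cycles and perversity were applied to character sums of growing dimension by Sawin \cite{Sa}. The passage from symplectic local systems to moments follows \cite{BDPW}, and the idea of finding the main term by an elementary count instead of a computation of stable homology appears in \cite{Wa}.

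\section{The family of curves and its local systems}
\label{sect_family}

Let $\kappa$ be a finite field of odd order $q$, let $N\ge2$, and let $R\in\kappa[x]$ be nonzero, of degree $d<2N$. We identify $\A^N$ with the space of monic polynomials of degree $N$ and put
\[
X=\{P\in\A^N\;|\;P^2-R\text{ is squarefree}\}.
\]
Fix a prime $\ell\nmid q$ and an isomorphism $\Ql\simeq\mathbb C$. For a family of smooth projective curves of genus $g=N-1$, let $V$ be the lisse sheaf of their first cohomology groups, twisted by $\Ql(1/2)$. It is symplectic and pure of weight zero. For a partition $\lambda$ with at most $g$ rows, $V_\lambda$ is the sheaf associated with the irreducible representation of ${\rm Sp}_{2g}$ of highest weight $\lambda$. \emph{Throughout, $k\ge1$ and $\lambda_1\le k$.} Thus $V_\lambda$ is a direct summand of $\bigotimes_{l=1}^k\wedge^{\lambda'_l}V$, where $\lambda'$ is the conjugate partition.

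We identify $\mathfrak{sp}(V)$ with $\Sym^2V$ by letting $v^2$ act as $v'\mapsto\langle v,v'\rangle v$. Cohomology is taken over $\bar\kappa$, and ``eigenvalue'' means an eigenvalue of the geometric Frobenius $\varphi$. When $\kappa$ is replaced by a finite extension, $q$ and $\varphi$ change accordingly. A lisse sheaf is \emph{unipotent} if over $\bar\kappa$ it is an iterated extension of constant sheaves. For an invertible function $f$, we write $t_f$ for its Kummer character on the geometric fundamental group, with values in $\mathbb Z_\ell(1)\simeq\mathbb Z_\ell$.

\begin{definition}
A number $\alpha$ is divisible by $q^w$, where $w\in\mathbb R$, if $\alpha q^{-w'}$ is an algebraic integer for some rational $w'\ge w$.
\end{definition}

We use the following known facts.
\begin{itemize}
\item[(F1)] The eigenvalues on $H^j_c(X,V_\lambda)$ are algebraic, and all their conjugates have modulus at most $q^{j/2}$ \cite{De}.
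\item[(F2)] If the eigenvalues of a constructible sheaf at every closed point $x$ of a variety are divisible by $(\#\kappa(x))^w$, with $w$ rational, then the eigenvalues on its compactly supported cohomology are divisible by $q^w$ \cite[XXI, 5.2.2]{SGA7}.
\item[(F3)] Let $\mathcal F$ be a constructible sheaf on $\A^N\times\Gm$ and let $\Psi\mathcal F$ be its complex of nearby cycles on $\A^N\times\{0\}$. We regard it as a complex over $\kappa$ by fixing a lift of Frobenius. Then $\dim{\rm Supp}\,\HH^c\Psi\mathcal F\le N-c$ \cite[4.4.2]{BBD}. The functor $\Psi$ commutes with smooth pull-back, and it preserves integrality of eigenvalues \cite{Zh}. The last statement applies to the extensions by zero of the tensor powers of $V(-1/2)$.
\item[(F4)] If a complex on an affine space is equivariant for a linear action of $\Gm$ with positive weights, then its compactly supported cohomology is its costalk at the origin. This is the contraction lemma, see \cite{Br}.
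\item[(F5)] The cohomology ring $A$ of the complement of an arrangement of affine hyperplanes defined over $\kappa$ is the Orlik--Solomon algebra on the Kummer classes $\omega_H$ of the hyperplanes, and $\varphi=q^j$ on $A^j$ \cite{Le}. We have $A=\bigoplus_LA_L$ over the nonempty flats $L$, with $A_L$ in degree ${\rm codim}\,L$ and $\omega_HA_L\subset A_{L\cap H}$ \cite{OT}.
\end{itemize}

\section{Two lemmas on configurations of points}

\subsection{A Laplacian estimate}
\label{sect_Laplacian}

Let $I$ be a finite set with $|I|\ge2$, and let $\beta_i$, $i\in I$, be the standard basis of $\mathbb C^I$. Let $K_I$ be the span of the differences $\beta_i-\beta_j$. Put $\mathfrak g_I=\mathfrak{sp}(K_I\oplus K_I^*)$, and let $h\in\mathfrak g_I$ act by $-1$ on $K_I$ and by $+1$ on $K_I^*$. For an edge $e=\{i,j\}\subset I$, put $Y_e=\frac12(\beta_i-\beta_j)^2\in\mathfrak g_I$. These elements commute.

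Take the exterior algebra on symbols $\omega_e$ and divide it by the relations $\omega_e\omega_{e'}=0$ for $e\cap e'\ne\emptyset$. The quotient has a basis indexed by the matchings on $I$. The \emph{matching complex} of a $\mathfrak g_I$-module $E$ is the tensor product of this algebra with $E$, with differential $\partial=\sum_e\omega_e\otimes Y_e$.

\begin{lemma}\label{lemma_Laplacian}
Let $E$ be irreducible, of highest weight $\nu$ with $\nu_1\le k$. Suppose that the matching complex has a nonzero cohomology class of degree $j$ represented by a cochain with values in the $\eta$-eigenspace of $h$. Then
\[
\eta\le-|\nu|+8\sqrt{k^3j|I|}.
\]
\end{lemma}
{\it Proof.} Give $K_I\oplus K_I^*$ its standard Hermitian structure, give $E$ a Hermitian structure invariant under the corresponding compact form, and declare the matchings orthonormal. Each $Y_e$ is the square of a real unit vector. So $Y_e,Y_e^*$ are standard generators of a long root $\mathfrak{sl}_2$, whose weights on $E$ lie in $[-k,k]$. Hence $\|Y_e\|\le k$. For disjoint $e,e'$ the two unit vectors are orthogonal, so $[Y_e,Y_{e'}^*]=0$.

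Let $\iota_e$ be the adjoint of multiplication by $\omega_e$. The Laplacian is
\[
\partial\partial^*+\partial^*\partial=\sum_{e,e'}\big(\omega_e\iota_{e'}\otimes Y_eY_{e'}^*+\iota_{e'}\omega_e\otimes Y_{e'}^*Y_e\big).
\]
The terms with $e,e'$ disjoint cancel. On a matching with $j$ edges, the terms with $e=e'$ are bounded below by the sum of $Y_e^*Y_e$ over the edges disjoint from the matching, and this omits at most $2j|I|$ edges. The terms in which $e,e'$ share one vertex form a Hermitian block matrix with at most $2j|I|$ nonzero blocks in each row, each of norm at most $k^2$. Thus in degree $j$,
\begin{equation}\label{Lap1}
\partial\partial^*+\partial^*\partial\ \ge\ \sum_eY_e^*Y_e-4j|I|k^2 .
\end{equation}

Let $Z_a$ be an orthonormal basis of $\Sym^2K_I$ for the form ${\rm tr}(ZZ'^*)$ of the standard representation. The Gram matrix of the $Y_e$ has entries $1$, $\frac14$, $0$ for equal, adjacent and disjoint edges. It equals $\frac12{\rm Id}+\frac14J^TJ$, where $J$ is the vertex--edge incidence matrix. So the $Y_e$ form a basis of $\Sym^2K_I$, and
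\begin{equation}\label{Lap2}
\sum_eY_e^*Y_e\ge\frac12\sum_aZ_a^*Z_a .
\end{equation}

Put $r=|I|-1$ and choose positive roots that include those of $\Sym^2K_I$. The operator $\sum Z_a^*Z_a$ commutes with $\mathfrak{gl}(K_I)$. Evaluating the Casimir operator on a $\mathfrak{gl}(K_I)$-highest vector of weight $\mu$ shows that this operator acts on the corresponding constituent by
\[
\tfrac14\big(\nu\cdot\nu-\mu\cdot\mu+2(\nu-\mu)\cdot\rho\big)\ \ge\ \tfrac12(\nu-\mu)\cdot\rho,\qquad\rho=(r,\dots,1).
\]
We have $(\nu-\mu)\cdot\rho=\sum_{a=1}^rS_a$, where $S_a=\sum_{b\le a}(\nu_b-\mu_b)$. Here $S_0=0$, $S_a\ge0$ and $|S_a-S_{a-1}|\le2k$. On the $\eta$-eigenspace of $h$, the last sum is $S_r=S:=|\nu|+\eta$. Therefore
\[
\sum_aS_a\ge\sum_{b\ge0}\max(S-2kb,0)\ge\frac{S^2}{4k}.
\]
By \eqref{Lap1} and \eqref{Lap2}, the Laplacian is at least $S^2/(16k)-4j|I|k^2$ on this eigenspace. It commutes with $h$, so our class has a nonzero harmonic representative there. Hence $S^2\le64k^3j|I|$. $\Box$

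\subsection{Configurations with a prescribed residue}

Let $\mathfrak m\in\kappa[x]$ be monic of degree $f\ge1$, with $r'$ distinct roots, all in $\kappa$. Let $U\subset\A^1$ be the complement of the roots, and let $C=\Conf_m(U)$ be the space of ordered $m$-tuples of distinct points of $U$. Let $G$ be the algebraic group of units modulo $\mathfrak m$. As a variety, $G\simeq\Gm^{r'}\times\A^{f-r'}$. Consider the map
\begin{equation}\label{pi}
\pi:C\to G,\qquad\pi(a)=\prod_{i=1}^m(x-a_i)\bmod\mathfrak m .
\end{equation}
For $m\ge f$ it is smooth of relative dimension $m-f$.

\begin{lemma}\label{lemma_slice}
Let $\E$ be a unipotent sheaf on $C$, let $v\in G(\kappa)$, and let $b>3m/2$. If the eigenvalues on $H_c^{b+2f-r'}(C,\E)$ are divisible by $q^w$, then those on $H_c^b(\pi^{-1}(v),\E)$ are divisible by $q^{w-f}$.
\end{lemma}
{\it Proof.} We first work over $\bar\kappa$. The perverse sheaves on $G$ that are shifts of unipotent sheaves form a Serre subcategory $\mathcal U$. For a complex $\mathcal K$, let $\deg\mathcal K$ be the supremum of those $j$ for which ${}^p\HH^j\mathcal K\notin\mathcal U$. We claim that
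\begin{equation}\label{degree}
\deg R\pi_!\E\le3m/2 .
\end{equation}
It suffices to treat $\E=\Ql$.

Let $p:G\times U\to G$ be the projection, and put $s_n(v,a)=v(x-a)^n$ for $n\ge1$. These maps are smooth, with fibres isomorphic to $U$. The functor $Rs_{n!}p^*$ preserves complexes with unipotent cohomology sheaves, and it raises perverse degrees by at most two \cite[4.2.4]{BBD}. So it raises $\deg$ by at most two.

For $n=1$ it raises $\deg$ by at most one. Indeed, let $\mathcal M$ be perverse and put $\mathcal N={}^p\HH^2Rs_{1!}p^*\mathcal M$. By \cite[4.2.6.2]{BBD}, $s_1^*\mathcal N[1]$ is a quotient of $p^*\mathcal M[1]$, and every such quotient has the form $p^*\mathcal N'[1]$. Restricting to a point of $U$ shows that $\mathcal N'$ is a translate of $\mathcal N$. Iterating $f$ times, we find that the pull-back of $\mathcal N$ by $U^f\to G$, $a\mapsto\prod(x-a_i)$, is constant. This map is the quotient by the symmetric group, since every residue has exactly one monic representative of degree $f$. The symmetric group has a fixed point, so it acts trivially on the constant cohomology sheaves. Thus $\mathcal N$ has constant cohomology sheaves and lies in $\mathcal U$.

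Now give $l$ points multiplicities $n_1,\dots,n_l\ge1$, of which $l_1$ are equal to one, and map them to $\prod(x-a_i)^{n_i}$. By the above, the direct image with compact supports of the constant sheaf on $U^l$ has $\deg\le2l-l_1$. We show by induction on $l$ that for $\Conf_l(U)$ it has $\deg\le2l-l_1/2$. A stratum of $U^l\setminus\Conf_l(U)$ is a configuration space of $l-j$ points, $j\ge1$, of which at least $l_1-2j$ have multiplicity one. So it has $\deg\le2l-l_1/2-j$, and the excision triangle completes the induction. The case $l=l_1=m$ is \eqref{degree}.

Let $\mathcal K={}^p\tau_{>3m/2}R\pi_!\E$, now over $\kappa$. Its cohomology sheaves are unipotent. The complementary truncation has cohomology sheaves in degrees at most $3m/2$, and compactly supported cohomology in degrees at most $3m/2+f$. Hence
\[
H_c^b(\pi^{-1}(v),\E)=(\HH^b\mathcal K)_v,\qquad H_c^{b+2f-r'}(C,\E)=H_c^{b+2f-r'}(G,\mathcal K).
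\]
We push $\mathcal K$ forward along the $f$ coordinates of $G$, one at a time. The cohomology sheaves stay unipotent. Let $\alpha$ be an eigenvalue on a stalk. On $\A^1$ a unipotent sheaf is geometrically constant, and $q\alpha$ occurs two degrees higher. On $\Gm$ the group $H^1_c$ of a unipotent sheaf is its space of geometric invariants. Applying the logarithm of monodromy repeatedly to an eigenvector shows that $\alpha q^{-j}$ occurs there for some $j\ge0$. Only $H^1_c$ and $H_c^2$ are nonzero, so the spectral sequence degenerates and this eigenvalue occurs one degree higher. In the end $\alpha q^{j}$ occurs in $H_c^{b+2f-r'}(G,\mathcal K)$ for some integer $j\le f$. $\Box$

\section{Degeneration of the curve}

Consider the curves $y^2=D(x)$ over $\A^N\times\A^1\ni(P,t)$, where
\begin{equation}\label{Dt}
D=P^2-t^{2N}R(x/t)=P^2-\Lambda R_t,\qquad\Lambda=t^{2N-d},\quad R_t=t^dR(x/t).
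\end{equation}
Note that $R_0$ is a nonzero multiple of $x^d$. Let $\mathcal F$ be the sheaf on $\A^N\times\Gm$ that equals $V_\lambda$ where $D$ is squarefree and is zero elsewhere. Put $\HH^c=\HH^c\Psi\mathcal F$.

In this section we fix a monic polynomial $P_1$ of degree $n$, with roots in $\kappa$, and study $\HH^c$ at the polynomials $P_1\prod_{i=1}^m(x-a_i)$, where $m=N-n$ and $a\in C=\Conf_m(U)$. The curve $U$ and the map $\pi$ of \eqref{pi} are those of the modulus
\[
\mathfrak m=xP_1^2,\qquad f=2n+1,
\]
and we assume $m\ge f$. The multiple roots of $P_1$ may contribute wild ramification to $\HH^c$. We avoid analysing it by moving only along the fibres of $\pi$.

\subsection{Monodromy of the vanishing cycles}

Let $B$ be the space of pairs $(D_1,\Lambda)$ with $D_1$ monic of degree $2n$, and let $b_0=(P_1^2,0)$. Let $T=C\times\Gm^m$, with points $\tau=(a,\sigma)$. Over $B\times T$ we have the curves
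\begin{equation}\label{model}
y^2=D_1(x)\prod_{i=1}^m\big((x-a_i)^2-\Lambda\sigma_i\big).
\end{equation}
Let $\W$ be their sheaf $V_\lambda$, extended by zero. Fix $\tau_0\in T(\kappa)$, and let $\W_0$ be the pull-back to $B\times T$ of $\W|_{B\times\tau_0}$. Near $b_0\times T$, both sheaves vanish on the divisor $\Lambda\,{\rm disc}D_1=0$ and are lisse off it.

Consider first the same family over $\mathbb C$. Near $(b_0,\tau_0)$ the branch points lie in small discs around the points $a_i$ and around the roots $\rho$ of $\mathfrak m$. Each disc contains an even number of them, so the covering has two separate sheets outside the discs. Let $\beta_i$ and $\delta_\rho$ be the classes of the boundary circles, lifted to one of these sheets. They are pairwise orthogonal. An arc from a branch point near $a_i$ to one near $a_j$, avoiding the other discs, lifts to a cycle $\xi_{ij}$ with
\begin{equation}\label{xi}
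\langle\xi_{ij},\beta_i\rangle=1,\qquad\langle\xi_{ij},\beta_j\rangle=-1,\qquad\langle\xi_{ij},\beta_l\rangle=0\quad(l\ne i,j).
\end{equation}
A loop of $\sigma_i$ is a half-twist and acts by $\exp(\beta_i^2)$; this fixes our sign convention. A loop of $a_i$ around $a_j$ is the twist about a circle enclosing both discs, divided by the twists about the two discs. Each circle has two lifts, so this loop acts by
\[
\exp\big(2(\beta_i+\beta_j)^2-2\beta_i^2-2\beta_j^2\big)=\exp(4\beta_i\beta_j).
\]
The same applies to a loop of $a_i$ around $\rho$. Thus $\gamma\in\pi_1(T)$ acts by
\begin{equation}\label{monodromy}
\exp\Big(\sum_it_{\sigma_i}(\gamma)\beta_i^2+4\sum_{i<j}t_{a_i-a_j}(\gamma)\beta_i\beta_j+4\sum_{i,\rho}t_{a_i-\rho}(\gamma)\beta_i\delta_\rho\Big).
\end{equation}
The local fundamental group at $(b_0,\tau_0)$ is the product of the braid groups of the discs around the $\rho$ and of the cyclic group generated by a loop of $\Lambda$. The braid groups fix all $\beta_i$ and $\xi_{ij}$, and the loop of $\Lambda$ acts by $\exp(\sum\beta_i^2)$.

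The next lemma carries this description over to $\kappa$.

\begin{lemma}\label{lemma_monodromy}
The sheaf $\mathcal I=\mathcal Hom(\W_0,\W)|_{b_0\times T}$ is lisse, and each of its stalks contains an isomorphism. Its stalk at $\tau_0$ contains a unique element $\bf 1$ that restricts to the identity over $B\times\tau_0$. For a suitable identification of $V$ with the homology of the complex curve:
\begin{itemize}
\item[(i)] an element $\gamma$ of the geometric fundamental group of $T$ carries $\bf 1$ to its composition with \eqref{monodromy};
\item[(ii)] the vectors $\beta_i$ and $\xi_{ij}$ are fixed by every element of the local geometric fundamental group at $(b_0,\tau_0)$ on which $t_\Lambda$ vanishes.
\end{itemize}
\end{lemma}
{\it Proof.} Lift $\tau_0$ and the distinct roots of $\mathfrak m$ to the ring $\mathcal O$ of Witt vectors of $\bar\kappa$. The family \eqref{model} is then defined over $\mathcal O$. Work on the open neighbourhood of $b_0\times T$ where the $m+1$ factors in \eqref{model} are pairwise coprime, both for $\tau$ and for $\tau_0$. Let $\jmath$ be the inclusion of the complement of $\Lambda\,{\rm disc}D_1=0$.

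Order the roots of $D_1$ and blow up the diagonals as in \cite{FM}. This gives a proper map $\tilde B\to B$ that is a finite \'etale Galois covering off the divisor. The preimage of the divisor has normal crossings relative to $\mathcal O$. The reduced fibre over $b_0$ is smooth and proper over $\mathcal O$, and the stratification induced on it is again given by a relative normal crossings divisor.

Let $\mathcal A$ be any lisse sheaf on the source of $\jmath$. It is tame along the boundary, because the generic points of the boundary have characteristic zero. By Abhyankar's lemma, its direct image on $\tilde B\times T$ is lisse on each stratum and commutes with base change on $T$; see \cite[XIII, \S2]{SGA1} and \cite[Th.~finitude, Appendice]{SGA45}. Pushing forward by the proper map and taking Galois invariants, we conclude that $(\jmath_*\mathcal A)|_{b_0\times T}$ is lisse over $T_{\mathcal O}$ and commutes with base change.

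Apply this to the sheaves of homomorphisms between $\W_0$ and $\W$. It shows that $\mathcal I$ is lisse and that $\bf 1$ exists and is unique. Composition is a morphism of lisse sheaves, so $\bf 1$ and all its parallel transports are invertible. The scheme $T_{\mathcal O}$ has a compactification with relative normal crossings. So the monodromy of $\mathcal I$ on the special fibre is the specialization of the complex monodromy \cite[XIII, 2.10]{SGA1}, which gives (i).

Finally, apply the same statement to the permutation sheaves of finite \'etale coverings. It shows that the local fundamental groups in the two characteristics have the same orbits on every such covering. They therefore have the same closed image in ${\rm Sp}(V)\times\mathbb Z_\ell$, where the second coordinate is $t_\Lambda$. This gives (ii). $\Box$

\subsection{Nearby cycles along the fibres of $\pi$}

The space $C$ is the complement of the hyperplanes $a_i=a_j$ and $a_i=\rho$. We write $t_H$ for the Kummer character of an equation of the hyperplane $H$.

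\begin{proposition}\label{prop_nearby}
Let $a^0\in C(\kappa)$, and let $F_0$ be the connected component through $a^0$ of the fibre of $\pi$. After a finite extension of $\kappa$, there is for each $c$ a lisse sheaf $\E$ on $C$, with stalk $E$ at $a^0$, that has the following properties.
\begin{itemize}
\item[(a)] The pull-back of $\HH^c$ to $F_0$ is $\E|_{F_0}$.
\item[(b)] The geometric monodromy of $\E$ is $\exp(\sum_Ht_HY_H)$, where the $Y_H$ are commuting nilpotent operators and $\varphi Y_H\varphi^{-1}=q^{-1}Y_H$.
\item[(c)] Let $I\subset\{1,\dots,m\}$ with $|I|\ge2$, and put $s=N-|I|$. Then $E$ is a $\mathfrak g_I$-module in which $Y_{\{a_i=a_j\}}=-2(\beta_i-\beta_j)^2$ for $i,j\in I$. The highest weights of its constituents satisfy $\nu_1\le k$ and $|\nu|\ge|\lambda|-2ks$.
\item[(d)] The element $h\in\mathfrak g_I$ commutes with the semisimple part of $\varphi$. The eigenvalues on its $\eta$-eigenspace are divisible by $q^{\eta/2-ks}$.
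\end{itemize}
\end{proposition}
{\it Proof.} Use the \'etale coordinates $(\tilde P_1,a,t)$, where $P=\tilde P_1P_2$, $P_2=\prod(x-a_i)$, and $\tilde P_1$ is monic of degree $n$. The space $C$ is given by $\tilde P_1=P_1$, $t=0$. Since $D\equiv P^2\bmod\Lambda$, Hensel's lemma gives an \'etale neighbourhood $\mathcal Z$ of $C$ on which
\[
D=D_1\prod_{i=1}^m\big((x-a_i')^2-\Lambda\sigma_i\big),\qquad D_1\equiv\tilde P_1^2,\quad a_i'\equiv a_i\pmod\Lambda .
\]
Substituting $x=a_i$ and dividing by $\Lambda$, we get
\begin{equation}\label{sigma}
\sigma_i|_C=\frac{R_0(a_i)}{P_1(a_i)^2\prod_{j\ne i}(a_i-a_j)^2}.
\end{equation}
This is invertible on $C$. After shrinking $\mathcal Z$, we obtain a map $\mathcal Z\to B\times T$ that sends $C$ into $b_0\times T$, and $\mathcal F$ is the pull-back of $\W$. Let $\tau_0$ be the image of $a^0$ in $T$.

Let $z$ be the remainder of $P_2^{-2}$ modulo $D_1$. Then $D_1$ divides $\tilde P_1^2-\Lambda R_tz$. Let $\Omega$ be the scheme of quadruples $(\tilde P_1,z,t,D_1)$ with this divisibility property, where $\deg z<2n$ and $D_1$ is monic of degree $2n$. Along $t=0$ we have $D_1=\tilde P_1^2$, and there $\Omega$ is \'etale over the space of triples $(\tilde P_1,z,t)$. The map $\mathcal Z\to\Omega$ is smooth along $C$, because $m\ge2n$ and the characteristic is odd. It contracts $F_0$ to a point, and the pull-back of $\W_0$ to $\mathcal Z$ comes from $\Omega$. By smooth base change, $\HH^c\Psi\W_0$ is geometrically constant on $F_0$. We identify its stalk with $E:=\HH^c_{a^0}$ by means of $\bf 1$, which is fixed by Frobenius.

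Evaluation of homomorphisms gives a morphism $\mathcal I\otimes E\to\HH^c$ on $F_0$. Every stalk of $\mathcal I$ contains an isomorphism. So this morphism is surjective and its target has constant rank, and therefore $\HH^c|_{F_0}$ is lisse. Let $\mathcal I'\subset\mathcal I|_C$ be the lisse subsheaf generated by $\bf 1$. By Lemma \ref{lemma_monodromy}(i), the kernel of the evaluation $\mathcal I'_{a^0}\otimes E\to E$ is stable under the geometric fundamental group of $C$. It is also stable under $\varphi$. Let $\E$ be the corresponding quotient of $\mathcal I'\otimes E$. It satisfies (a).

Substituting \eqref{sigma} into \eqref{monodromy} gives the monodromy in (b), with
\[
Y_{\{a_i=a_j\}}=4\beta_i\beta_j-2\beta_i^2-2\beta_j^2=-2(\beta_i-\beta_j)^2 .
\]
Conjugation by $\varphi$ divides the Kummer characters by $q$, which completes (b). The same argument on $T$, for the sheaf $V$, gives $\varphi\beta_i^2\varphi^{-1}=q^{-1}\beta_i^2$.

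Let $\mathfrak M$ be the Milnor fibre at $a^0$, that is, the geometric generic fibre over the $t$-line of the strict localization of $\mathcal Z$. Let $\jmath:\mathfrak M^\circ\to\mathfrak M$ be the open part where $D$ is squarefree. Then $E=H^c(\mathfrak M,\jmath_!V_\lambda)$. All roots of $\Lambda$ exist on $\mathfrak M$. By Lemma \ref{lemma_monodromy}(ii), the $\varphi$-module $V^{\rm inv}=H^0(\mathfrak M^\circ,V)$ contains all $\beta_i$ and $\xi_{ij}$. After a quadratic extension of $\kappa$ we have $\varphi\beta_i=q^{-1/2}\beta_i$.

By \eqref{xi}, the space $K_I$ embeds in $V^{\rm inv}$, and the symplectic form maps $V^{\rm inv}$ onto $K_I^*$. The form is $\varphi$-invariant. So we can lift $K_I^*$ to the generalized $q^{1/2}$-eigenspace of $V^{\rm inv}$, which is isotropic. This gives an orthogonal decomposition of sheaves on $\mathfrak M^\circ$,
\begin{equation}\label{split}
V=V'\oplus V'',\qquad V''=K_I\oplus K_I^*\ \text{ constant},\qquad{\rm rank}\,V'=2s .
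\end{equation}
The Lie algebra $\mathfrak g_I=\Sym^2V''$ acts on the sheaf $V_\lambda$, and hence on $E$. The constituents of $E$ occur in the restriction of $V_\lambda$ from $\mathfrak{sp}_{2g}$ to $\mathfrak{sp}_{2g-2s}$. By the symplectic branching rule \cite[\S8.1]{GW} they satisfy $\lambda_{a+2s}\le\nu_a\le\lambda_a$ for all $a$. This proves (c).

The action $\Sym^2V^{\rm inv}\otimes E\to E$ is $\varphi$-equivariant, and $h\in K_I\cdot K_I^*$ lies in the generalized eigenspace of the eigenvalue $1$. This proves the first statement of (d). For the second, embed $E$ in
\[
H^c\big(\mathfrak M,\jmath_!(\wedge V)^{\otimes k}\big)=H^c\big(\mathfrak M,\jmath_!(\wedge V')^{\otimes k}\big)\otimes(\wedge V'')^{\otimes k}.
\]
The $\eta$-eigenspace of $h$ is spanned by products of two factors. The first lies in the group $H^c(\mathfrak M,\jmath_!(\wedge^{\le2s}V)^{\otimes k})$, whose eigenvalues are divisible by $q^{-ks}$ by (F3). The second lies in the generalized $q^{\eta/2}$-eigenspace of $(\wedge V^{\rm inv})^{\otimes k}$. Multiplication is $\varphi$-equivariant, so (d) follows. $\Box$

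\begin{proposition}\label{prop_divisible}
Let $\E$ be as in Proposition \ref{prop_nearby}, and let $0\le j\le m/2-1$. The eigenvalues on $H_c^{2m-j}(C,\E)$ are divisible by $q^w$, where
\[
w=m-j+\frac{|\lambda|}2-2k(n+2j)-4\sqrt{k^3jN}.
\]
\end{proposition}
{\it Proof.} By Poincar\'e duality, these eigenvalues are $q^m$ divided by the eigenvalues on $H^j(C,\E^\vee)$. Filter $E^\vee$ by the integer part of $\log_q$ of the modulus of the eigenvalue. By (b), this is a filtration of $\E^\vee$ with geometrically constant quotients, and the first differential of its spectral sequence is $\sum_H\omega_H\otimes Y_H$. So every eigenvalue on $H^j(C,\E^\vee)$ occurs in the $j$-th cohomology of the complex
\[
\Big(A\otimes E^\vee,\ \sum_H\omega_H\otimes Y_H\Big),\qquad A=H^*(C,\Ql).
\]

On a flat $L$, call an index $i$ \emph{single} if $a_i$ is equal to no other coordinate and to no root of $\mathfrak m$. Call $\{i,i'\}$ a \emph{pair} if $a_i$ and $a_{i'}$ are equal to each other and to nothing else. Filter the complex, using (F5), by ${\rm codim}\,L$ minus the number of pairs of $L$. A nonzero product with $\omega_H$ preserves this number if $H$ joins two single indices, and increases it otherwise. Therefore the graded complex is a direct sum over the flats $L_0$ without pairs. The summand of $L_0$ is the tensor product of $A_{L_0}$ with the matching complex of $E^\vee$ on the set $I$ of single indices of $L_0$. By (c), its differential is that of Section \ref{sect_Laplacian}, up to a nonzero scalar.

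Only the flats with ${\rm codim}\,L_0\le j$ contribute to degree $j$. For them $|I|\ge m-2j$, so $s=N-|I|\le n+2j$. The matching complex splits according to the joint eigenvalues of $h$ and $\varphi$. A nonzero class of total degree $j$ with values in the joint eigenspace $(\eta,\alpha^{-1})$ of $E^\vee$ has eigenvalue $q^j\alpha^{-1}$. By Lemma \ref{lemma_Laplacian} and (c),
\[
-\eta\ge|\lambda|-2ks-8\sqrt{k^3jN}.
\]
The number $\alpha$ is an eigenvalue on the $(-\eta)$-eigenspace of $E$, so by (d) it is divisible by $q^{-\eta/2-ks}$. The eigenvalue on $H_c^{2m-j}(C,\E)$ is $q^{m-j}\alpha$, and the proposition follows. $\Box$

\section{The vanishing theorem}

\begin{theorem}\label{thm_vanishing}
Let $R$ be a nonzero polynomial of degree less than $2N$ over a finite field of odd characteristic. Let $\lambda$ be a partition with at most $N-1$ rows and $\lambda_1\le k$. Then
\[
H^j(X,V_\lambda)=0\quad\text{and}\quad H_c^{2N-j}(X,V_\lambda)=0\qquad\text{for}\quad j<\Big\lfloor\frac{|\lambda|^2}{10^4k^3N}\Big\rfloor .
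\]
\end{theorem}

\begin{corollary}
The same vanishing holds over every algebraically closed field of characteristic other than two. In particular, it holds for the singular cohomology of the complex family of Toda curves of order $N$ and genus $N-1$, and of the complex families \eqref{curve} of Seiberg--Witten curves with arbitrary masses.
\end{corollary}
{\it Proof.} The coefficients of $R$ lie in a finitely generated domain in which $2\ell$ is invertible. The groups $H^*_c(X,V_\lambda)$ are the stalks of constructible sheaves on its spectrum. These sheaves are lisse on a dense open set on which $R\neq0$, and Theorem \ref{thm_vanishing} applies at the closed points of that set. $\Box$

\medskip
{\it Proof of Theorem \ref{thm_vanishing}.} The two statements are equivalent by Poincar\'e duality. Put
\[
i=\Big\lfloor\frac{|\lambda|^2}{10^4k^3N}\Big\rfloor,\qquad w_0=N+\frac{|\lambda|}{10}.
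\]
We may assume $i\ge1$. Since $|\lambda|\le kN$, we have $i\le N/10^4$. We claim that
\begin{equation}\label{claim}
\text{the eigenvalues on }H_c^{j}(\A^N,\Psi\mathcal F)\text{ are divisible by }q^{w_0}\text{ for all }j\ge2N-i .
\end{equation}

Write $P=P_1P_2$, where $P_2$ collects the simple nonzero roots, and stratify $\A^N$ by the multiplicity of the root $0$ and by the multiplicities of the other roots. On a stratum, let $n=\deg P_1$ and $m=N-n$, and let $r\le n/2$ be the number of distinct nonzero roots of $P_1$. Up to a universal homeomorphism, the stratum is the quotient of $Z=\Conf_{r+m}(\Gm)$ by a finite group. So it suffices to prove the divisibility for the groups $H_c^{j-c}(Z,\HH^c)$ with $j\ge2N-i$.

The support of $\HH^c$ on $Z$ has dimension at most $N-n/2$, and also at most $N-c$ by (F3). If the group is nonzero, then $j-c\le(N-n/2)+(N-c)$. Thus we may assume
\[
n\le2i,\qquad r\le i,\qquad f=2n+1\le5i .
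\]

Map $Z$ to the space $S$ of pairs formed by the ordered nonzero roots of $P_1$ and a unit modulo $\mathfrak m=xP_1^2$, the unit being $P_2$. The fibres $F$ are the fibres of the maps $\pi$ and have pure dimension $m-f$. By Proposition \ref{prop_nearby}(a), the support of $\HH^c$ is a union of connected components of fibres. Its image in $S$ therefore has dimension at most $N-c-(m-f)$. Consider a term of the Leray spectral sequence that involves $H_c^b(F,\HH^c)$ and contributes to $H_c^{j-c}(Z,\HH^c)$. It must satisfy $j-c-b\le2(N-c-m+f)$, whence
\[
b\ge2(m-f)-i>3m/2 .
\]

Take a closed point of $S$, and extend its residue field so that Proposition \ref{prop_nearby} applies to each component $F_0$ of the fibre $F$ over it. The group $H^b_c(F_0,\HH^c)$ is a direct summand of $H_c^b(F,\E)$. The modulus has $r'=r+1$ distinct roots, and $b+2f-r'=2m-j'$ with $j'\le i+r+1\le3i$. By Proposition \ref{prop_divisible} and Lemma \ref{lemma_slice}, the eigenvalues on $H_c^b(F,\E)$ are divisible by the order of the field raised to the power
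\[
(N-2i)-3i+\frac{|\lambda|}2-16ki-4\sqrt{3k^3iN}-5i\ \ge\ N+\frac{|\lambda|}2-33\sqrt{k^3iN}\ \ge\ w_0 .
\]
Now (F2), applied on $S$, proves \eqref{claim}.

The group $\Gm$ acts on $\A^N\times\A^1$ with positive weights, by $\theta\cdot(P,t)=(\theta^NP(x/\theta),\theta t)$, and the family \eqref{Dt} is equivariant. Let $\jmath$ be the inclusion of $\A^N\times\Gm$. The complex $R\jmath_*\mathcal F$ has zero costalk at the origin, so by (F4) it has no compactly supported cohomology. Hence
\[
H_c^{j+1}(\A^N\times\Gm,\mathcal F)\simeq H_c^j\big(\A^N,(R\jmath_*\mathcal F)|_{t=0}\big).
\]
By equivariance, the left hand side is $H_c^{j+1}(X\times\Gm,V_\lambda\boxtimes\Ql)$, which contains $H_c^j(X,V_\lambda)$. The right hand side is an extension of the inertia invariants of $H_c^j(\A^N,\Psi\mathcal F)$ by the inertia coinvariants of $H_c^{j-1}(\A^N,\Psi\mathcal F)(-1)$.

By \eqref{claim}, every eigenvalue $\alpha$ on $H_c^j(X,V_\lambda)$ with $j>2N-i$ is divisible by $q^{w_0}$. By (F1), all its conjugates have modulus at most $q^N$. So $\alpha q^{-w_0}$ is a nonzero algebraic integer all of whose conjugates lie in the open unit disc. No such number exists, and therefore $H_c^j(X,V_\lambda)=0$. $\Box$

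\section{Applications to moments of $L$-functions}

We now fix $\kappa=\F_q$ and a nonzero $R\in\F_q[x]$, and let $N$ grow. Implied constants may depend on $q$, $k$ and $R$. The symbol $C_k$ denotes constants that depend only on $k$. We write $\langle\,\cdot\,\rangle$ for the average over $P\in X(\F_q)$, and $D=P^2-R$.

Let $\Theta_P$ be the Frobenius class on $V$ at $P$. The numerator of the zeta function of the curve, normalized to have its zeros on the unit circle, is
\begin{equation}\label{L}
\mathcal L_P(u)=\det(1-u\Theta_P)=\frac1{1-uq^{-1/2}}\sum_{M\text{ monic}}\Big(\frac DM\Big)(uq^{-1/2})^{\deg M}.
\end{equation}
In particular, $L(\frac12,\chi_D)=(1-q^{-1/2})\mathcal L_P(1)$.

For a monic prime $\varpi$, put $|\varpi|=q^{\deg\varpi}$. Let $\mathbb E_\varpi$ be the average over the residues $P$ modulo $\varpi^2$ with $\varpi^2\nmid D$. For $u=(u_1,\dots,u_k)$, put $z_l=u_l^{\deg\varpi}|\varpi|^{-1/2}$ and
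\[
\Phi_\varpi(u)=\mathbb E_\varpi\prod_{l=1}^k\Big(1-\Big(\frac D\varpi\Big)z_l\Big)^{-1},\qquad\Phi(u)=\prod_{l=1}^k(1-u_lq^{-1/2})^{-1}\prod_\varpi\Phi_\varpi(u).
\]
If $\varpi\nmid R$, the sum of $(\frac D\varpi)$ over $P$ modulo $\varpi$ is $-1$, and at most two terms vanish. So
\[
\Phi_\varpi=1+\sum_{l\le l'}z_lz_{l'}+O\big(|z|/|\varpi|+|z|^4\big).
\]
It follows that
\begin{equation}\label{A}
\mathcal A(u)=\Phi(u)\prod_{l\le l'}(1-u_lu_{l'})
\end{equation}
is holomorphic for $|u_l|<q^{1/4}$. This continues $\Phi$ meromorphically.

\begin{theorem}\label{thm_moments}
For every $k\ge1$ there is $q_0(k)$ with the following property. For every odd prime power $q>q_0(k)$ and every nonzero $R\in\F_q[x]$, as $N=g+1\to\infty$,
\begin{equation}\label{recipe}
\Big\langle\prod_{l=1}^k\mathcal L_P(u_l)\Big\rangle=\sum_{\epsilon\in\{\pm1\}^k}\Phi(u_1^{\epsilon_1},\dots,u_k^{\epsilon_k})\prod_{l=1}^ku_l^{g(1-\epsilon_l)}+O(q^{-\delta N}),\qquad\delta=\frac1{10^6k^3},
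\end{equation}
uniformly for $|u_1|=\dots=|u_k|=1$. The singularities of the sum on this torus are removable.
\end{theorem}

\begin{corollary}\label{cor_central}
Under the same assumptions, \eqref{intro_moments} holds with a polynomial $\mathcal Q_k$ whose leading term is
\[
(2N)^{k(k+1)/2}\ \prod_{j=1}^k\frac{j!}{(2j)!}\ \prod_\varpi\Big(1-\frac1{|\varpi|}\Big)^{k(k+1)/2}\Phi_\varpi(1,\dots,1).
\]
The product over the primes is positive.
\end{corollary}

The proof uses two lemmas, one for large partitions and one for small ones. Let $\chi_\lambda$ be the character of the representation of ${\rm Sp}_{2g}$ of highest weight $\lambda$.

\begin{lemma}\label{lemma_large}
If $\lambda_1\le k$ and $|\lambda|\ge N/5$, then $\sum_{P\in X(\F_q)}\chi_\lambda(\Theta_P)=O(C_k^Nq^{N-2\delta N})$.
\end{lemma}
{\it Proof.} By the trace formula, (F1) and Theorem \ref{thm_vanishing}, it suffices to show that the sum of the dimensions of the groups $H_c^j(X,V_\lambda)$ is at most $C_k^N$. We work over $\bar\kappa$.

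Let $\mathcal S(f)$ denote the quadratic Kummer sheaf of a function $f$, extended by zero. Let $\tilde V$ be the sheaf on $X$ with stalks $H^1_c(\A^1,\mathcal S(D))$. It is an extension of $V$ by a constant sheaf of rank one, so there are exact sequences $0\to\wedge^{a-1}V\to\wedge^a\tilde V\to\wedge^aV\to0$. At the cost of a factor $N^k$, it is therefore enough to treat the sheaves $\bigotimes_l\wedge^{a_l}\tilde V$ with $0\le a_l\le g$.

By the symmetric K\"unneth formula, the compactly supported cohomology of such a sheaf is, up to a shift, that of $\mathcal S({\rm Res}(M,D))$ on the space of tuples $(P,M_1,\dots,M_k)$. Here $P\in X$, the $M_l$ are monic of degrees $a_l$, and $M=M_1\cdots M_k$ is prime to $D$. Adjoining a residue $y$ modulo $M$ with $y^2\equiv D$ gives a finite \'etale covering $\mathcal Y$ of this space. On $\mathcal Y$ we have ${\rm Res}(M,D)={\rm Res}(M,y)^2$, so our cohomology is a direct summand of $H_c^*(\mathcal Y,\Ql)$.

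Introduce as extra variables the inverse of $y$ modulo $M$, the inverse of $D'$ modulo $D$, and the cofactors in the three congruences. All of them are uniquely determined. This presents $\mathcal Y$ as a closed subvariety of an affine space of dimension $n=O_k(N)$, given by equations of degree at most $e=k+2$. By the theorem of Wan and Zhang \cite[\S1.1]{WZ}, the sum of the compactly supported Betti numbers of such a variety is less than $3(24e+12)^n$. $\Box$

\begin{lemma}\label{lemma_small}
Let $q>16$. Then $\#X(\F_q)\sim c\,q^N$ with $c>0$. For $a_1+\dots+a_k\le N/4$, the coefficients of $u_1^{a_1}\cdots u_k^{a_k}$ in $\langle\prod_l\mathcal L_P(u_l)\rangle$ and in $\Phi(u)$ differ by $O(2^Nq^{-N/8})$.
\end{lemma}
{\it Proof.} Let $M$ be monic of degree at most $N/4$. Detect the squarefree $D$ by the sum $\sum_{Q^2|D}\mu(Q)$ over monic $Q$, where $\mu$ is the M\"obius function. For squarefree $Q$, the congruence $P^2\equiv R$ has $O(2^{\deg Q})$ solutions modulo $Q^2$.

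If $\deg Q\le N/4$, then $P$ is exactly equidistributed modulo $Q^2M$. The terms with $N/4<\deg Q\le2N/3$ contribute
\[
O\Big(\sum_{N/4<j\le2N/3}(2q)^j(q^{N-2j}+1)\Big)=O(2^Nq^{3N/4}).
\]
The same bound holds for the error made by completing the main term to a sum over all $Q$.

If $\deg Q>2N/3$, we have a solution of the Pell equation
\[
P^2-\Delta Q^2=R
\]
with $\Delta$ monic of even degree less than $2N/3$. For $N>\deg R$, the polynomial $\Delta$ is not a square. The element $P+Q\sqrt\Delta$ generates an ideal dividing $R$ in the maximal order of $\F_q(x,\sqrt\Delta)$, and there are at most $4^{\deg R}$ such ideals. At one of the two infinite places its expansion begins with $2x^N$. So the ideal determines its divisor, and hence the element itself. These terms therefore contribute $O(q^{2N/3})$.

By the Chinese remainder theorem we obtain
\[
\sum_{P\in X(\F_q)}\Big(\frac DM\Big)=c\,q^N\prod_{\varpi^e\|M}\mathbb E_\varpi\Big(\frac D\varpi\Big)^e+O(2^Nq^{3N/4}).
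\]
Here $c$ is the product of the local densities of the condition $\varpi^2\nmid D$. They are positive and equal to $1+O(|\varpi|^{-2})$, so $c>0$. Now expand \eqref{L}. A coefficient of total degree $a\le N/4$ involves $q^a$ tuples of polynomials, each with weight $q^{-a/2}$. The factors $(1-u_lq^{-1/2})^{-1}$ change the error by a bounded factor. $\Box$

\medskip
{\it Proof of Theorem \ref{thm_moments}.} Put
\[
W(u)=\prod_{l<l'}(u_l-u_{l'})\prod_{l\le l'}(1-u_lu_{l'})=\det\big(u_l^{k-j}-u_l^{k+j}\big)_{l,j=1}^k .
\]
The dual Cauchy identity for symplectic groups \cite{BuG} and Weyl's character formula for ${\rm Sp}_{2k}$ give
\begin{equation}\label{Cauchy}
W(u)\prod_{l=1}^k\mathcal L_P(u_l)=\sum_\lambda(-1)^{|\lambda|}\chi_\lambda(\Theta_P)\det\big(u_l^{a_j}-u_l^{2g+2k-a_j}\big)_{l,j=1}^k,\qquad a_j=\lambda_j'+k-j .
\end{equation}
The sum is over the partitions with at most $g$ rows and at most $k$ columns. Let
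\[
S_N(u)=\sum_\lambda(-1)^{|\lambda|}\langle\chi_\lambda(\Theta_P)\rangle\det(u_l^{a_j}).
\]
This is the part of $W\langle\prod_l\mathcal L_P(u_l)\rangle$ in which all exponents are less than $g+k$.

Compare $S_N$ with $W\Phi$. In total degree at most $N/4$, their coefficients differ by $O(2^Nq^{-N/8})$, by Lemma \ref{lemma_small}. In total degree $a>N/4$ we have $|\lambda|=a-k(k-1)/2\ge N/5$ for large $N$. There the coefficients of $S_N$ are $O(C_k^Nq^{-2\delta N})$ by Lemma \ref{lemma_large}, and those of $W\Phi$ are $O(q^{-a/5})$ by \eqref{A}. Since $S_N$ has degree $O_k(N)$, for large $q$ we get
\begin{equation}\label{SN}
S_N(u)=W(u)\Phi(u)+O(C_k^Nq^{-2\delta N})\qquad\text{for }|u_l|\le2 .
\end{equation}

Write $u^\epsilon=(u_l^{\epsilon_l})_l$. Expanding the determinants by rows gives
\[
W(u)\Big\langle\prod_l\mathcal L_P(u_l)\Big\rangle=\sum_\epsilon S_N(u^\epsilon)\prod_{\epsilon_l=-1}(-u_l^{2g+2k}),\qquad W(u)=W(u^\epsilon)\prod_{\epsilon_l=-1}(-u_l^{2k}).
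\]
Denote the sum in \eqref{recipe} by $\mathcal T(u)$. By \eqref{SN},
\[
W(u)\Big(\Big\langle\prod_l\mathcal L_P(u_l)\Big\rangle-\mathcal T(u)\Big)=O(C_k^Nq^{-2\delta N})\qquad\text{for }\tfrac12\le|u_l|\le2 .
\]
The function $W\mathcal T\prod u_l^{-g-k}$ is holomorphic on this domain. It changes sign under the transpositions and under each inversion of a variable, so it is divisible by $W$. Thus $\mathcal T$ is holomorphic there.

Fix $1<\rho_1<\dots<\rho_k<2$. The polynomial $W$ does not vanish on the tori $|u_l|=\rho_l^{\pm1}$. Cauchy's formula on the product of the annuli therefore gives \eqref{recipe} with the error $O(C_k^Nq^{-2\delta N})$. It remains to take $q_0(k)$ so large that $q^\delta\ge C_k$. $\Box$

\medskip
{\it Proof of Corollary \ref{cor_central}.} Expand the antisymmetric function $W\Phi=\mathcal A\prod_{l<l'}(u_l-u_{l'})$ as $\sum_ac_a\det(u_l^{a_j})$, over $a_1>\dots>a_k\ge0$. The coefficients $c_a$ decay exponentially and do not depend on $N$. We have
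\[
\mathcal T(u)=\sum_ac_a\,\frac{\det\big(u_l^{a_j}-u_l^{2g+2k-a_j}\big)}{W(u)} .
\]
Weyl's dimension formula gives
\[
\mathcal T(1,\dots,1)=\sum_ac_a\,\frac{\prod_j(g+k-a_j)\prod_{j<j'}(a_j-a_{j'})(2g+2k-a_j-a_{j'})}{1!\,3!\cdots(2k-1)!}.
\]
This is a polynomial in $g$ of degree at most $k(k+1)/2$. Moreover,
\[
\sum_ac_a\prod_{j<j'}(a_j-a_{j'})=\mathcal A(1,\dots,1)\prod_{j=1}^k(j-1)! .
\]
So its leading term is $\mathcal A(1,\dots,1)(2g)^{k(k+1)/2}\prod_jj!/(2j)!$. Multiplying by $(1-q^{-1/2})^k$ gives the stated formula. The Euler product converges absolutely and its factors are positive. $\Box$

\end{document}
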